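\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\U}{\mathbf U}
\newcommand{\kk}{\mathfrak k}\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newtheorem{theorem}{Theorem}\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}\newtheorem{corollary}{Corollary}

\title{\bf Simple and unitarizable quantum Harish-Chandra modules over
$U_q\mathfrak u_{m,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
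For all $m\ge n$ and $0<q<1$ we classify the simple Harish-Chandra modules
over $U_q\mathfrak u_{m,n}$, and we express their multiplicities and their
unitarizability in classical terms. A simple module is given by an integer
$r\le n$, a simple module of $U(m-r,n-r)$, and a simple module of $U(k+r,r)$
with $k$ large. It is unitarizable exactly when both classical modules are.

In particular, the strange series, which disappears at $q=1$, is governed by
a stable part of the unitary duals of the groups $U(k+r,r)$.
\end{abstract}

\section{Introduction}

This paper concerns the algebra $U_q\mathfrak u_{m,n}$ of symmetries of the
quantum matrix ball. We classify all its simple Harish-Chandra modules and
determine which of them are unitarizable. No restriction is placed on
$q\in(0,1)$ or on the central character.

The classification of unitarizable modules is posed in the lectures
\cite{Va}, where it is noted to be open even for $\mathfrak{su}_{2,2}$. The
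published results known to us deal with particular families. Groza, Iorgov
and Klimyk \cite{GIK} treated the principal series for $n=1$. Bershtein
\cite{B} settled reducibility and unitarizability for the degenerate
principal series of $U_q\mathfrak{su}_{n,n}$. The spherical principal series
was constructed in \cite{BSV}, and a Bernstein functor in \cite{SSV}. Both
\cite{GIK} and \cite{B} contain a \emph{strange series} of unitarizable
modules with no counterpart for $U(m,n)$. So the answer cannot be a plain
deformation of the classical one.

Our answer has the following form. The central character of a simple module
is a multiset of $m+n$ nonzero complex numbers, of which an even number $2r$
are negative. The other entries belong to a representation of $U(m-r,n-r)$.
The negative entries belong to a representation of $U(k+r,r)$, where $k$ is
any sufficiently large integer. These two representations determine the
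module, its multiplicities and its unitarizability. We do not describe the
classical unitary duals anew; an algorithm for them is given in \cite{ALTV}.
For $n\le2$, and so for $\mathfrak{su}_{2,2}$, the result is an explicit
list.

We use a quantum version of the functor of Etingof, Freund and Ma
\cite{EFM} to modules over a Hecke algebra. In the classical case Ma
\cite{Ma} computed this functor on principal series, and Ciubotaru and Trapa
\cite{CT} applied it to unitarity; see \cite{CW} for $GL_n(\C)$. Related
quantum constructions appear in \cite{DR,JM,OR}. Our Hecke algebra is
degenerate, in that one of its parameters is zero. The main step is to move
this parameter away from zero and only then let $q\to1$. This is how the
groups $U(k+r,r)$ arise. The deformation builds on Lusztig's reduction
\cite{Lu}, its use for unitarity by Barbasch and Moy \cite{BM}, and the
scaling of parameters in \cite{So}. For complex quantum groups, unitarity
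was compared with the classical case by Arano \cite{Ar}.

The plan of the paper is as follows. In Section \ref{def} we define the
parameters and state the results (Theorems \ref{T1} and \ref{T2}). In Section
\ref{fun} we construct the functor, and in Section \ref{ps} we find its image
on simple modules (Corollary \ref{bij}). Section \ref{defo} is devoted to the
deformation. Section \ref{small} contains auxiliary statements on $U(k+r,r)$.
Simple modules are classified in Section \ref{cls} and unitarizable ones in
Section \ref{unit}. The proof of Proposition \ref{gen} is placed in the
Appendix.

\section{Definition of the modules and of their parameters}\label{def}

Let $q=e^{-h/2}\in(0,1)$, $m\ge n\ge0$ and $N=m+n$. The algebra
$\U=U_q\mathfrak{gl}_N$ has generators $E_i,F_i,q^{\pm\epsilon_j}$. Put
$K_i=q^{\epsilon_i-\epsilon_{i+1}}$. As in \cite{B},
\[
\triangle E_i=E_i\otimes1+K_i\otimes E_i,\quad
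\triangle F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\quad E_i^*=\pm K_iF_i,
\]
with the minus sign for $i=m$ only, and the $q^{\epsilon_j}$ are
self-adjoint. Then $U_q\mathfrak u_{m,n}=(\U,*)$. The subalgebra $U_q\kk$ is
generated by all the generators except $E_m,F_m$.

A \emph{quantum Harish-Chandra module} is a weight $\U$-module with weights
in $\Z^N$ which is locally finite over $U_q\kk$. It is \emph{unitarizable} if
it has a positive definite invariant Hermitian form. Restriction identifies
the simple modules, taken up to twists by powers of $\det$, with those of
$U_q\mathfrak{su}_{m,n}$. A \emph{classical module} is a
$(\mathfrak{gl}_N,K)$-module for $U(m,n)$, where $K=U(m)\times U(n)$. We
refer to this as the case $q=1$. In both cases the $K$-types are labelled by
pairs $(\alpha,\beta)$ of dominant weights, and $\ch M$ is the formal sum of
the $K$-types of $M$.

Let $L(\lambda)$ be the simple finite dimensional module with highest weight
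$\lambda$, and put $\rho_j=\frac{N+1}2-j$. Let $Z$ be the algebra of central
elements that act on the $L(\lambda)$ by symmetric Laurent polynomials in
$\zeta_j=q^{2(\lambda_j+\rho_j)}$. Together with
$q^{\pm(\epsilon_1+\dots+\epsilon_N)}$ it generates the center. A
\emph{central character} is thus a multiset $\zeta$ of $N$ nonzero numbers.
For $q=1$, $Z$ is the center, and its characters are the infinitesimal
characters.

A \emph{principal parameter} is a triple $\omega=(\xi,\mu,\nu)$, where $\xi$
is a highest weight of $U(m-n)$, $\mu\in\Z^n$ and $\nu\in\C^n$. The classical
principal series $I(\omega)$ is obtained by normalized induction from $\xi$
and the characters $(z/|z|)^{\mu_i}|z|^{\nu_i}$ of $\C^\times$. Its
infinitesimal character is
\[
\lambda(\omega)=\Big\{\frac{\mu_i\pm\nu_i}2\Big\}_{i\le n}\cup
\Big\{\xi_j+\frac{m-n+1}2-j\Big\}_{j\le m-n}.
\]

Denote by $\mathcal R_{m,n}$ the set of classes of simple classical modules
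whose infinitesimal character satisfies $|\im\lambda_j|<\pi/h$ for all $j$.
Denote by $\mathcal S_r$ the set of multisets
\[
\gamma=\{(\mu_1,\nu_1),\dots,(\mu_r,\nu_r)\},\qquad \mu_i\in\Z,\quad
\nu_1\ge\dots\ge\nu_r\ge0 .
\]
Write $\gamma'\sim\gamma$ if the multisets $\{\mu'_i\pm\nu'_i\}$ and
$\{\mu_i\pm\nu_i\}$ coincide. Each class is finite. For $k\ge1$ call $\gamma$
\emph{$k$-small} if $|\mu_i|+\nu_i<k+1$ for all $i$.

For such $\gamma$ let $I_k(\gamma)$ be the principal series $I(0,\mu,\nu)$ of
$U(k+r,r)$. We shall see that it has a unique simple quotient $J_k(\gamma)$,
and that in the Grothendieck group
\begin{equation}\label{kappa}
[J_k(\gamma)]=\sum_{\gamma'\sim\gamma}\kappa(\gamma,\gamma')\,[I_k(\gamma')]
\end{equation}
with integers $\kappa(\gamma,\gamma')$ independent of $k$.

\begin{theorem}\label{T1}
There is a bijection $(R,\gamma)\mapsto\cL(R,\gamma)$, defined by
(\ref{main}) below, from
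\[
\bigsqcup_{r=0}^n\ \mathcal R_{m-r,n-r}\times\mathcal S_r
\]
onto the set of classes of simple quantum Harish-Chandra modules. If $R$ has
infinitesimal character $\{\lambda_j\}$, then $\cL(R,\gamma)$ has central
character $\{q^{2\lambda_j}\}\cup\{-q^{\mu_i\pm\nu_i}\}$. Moreover,
\begin{equation}\label{char}
\ch\cL(R,\gamma)=\sum_{\gamma'\sim\gamma}\kappa(\gamma,\gamma')\,
\ch\Ind_{\mathbb T^r\times K'}^K(\mu'\otimes R).
\end{equation}
Here $K'=U(m-r)\times U(n-r)$, and $\mathbb T^r$ is the maximal torus of
$U(r)$ embedded diagonally in $U(r)\times U(r)$.
\end{theorem}

\begin{theorem}\label{T2}
Choose any $k$ for which $\gamma$ is $k$-small. The module $\cL(R,\gamma)$ is
unitarizable if and only if $R$ is unitarizable for $U(m-r,n-r)$ and
$J_k(\gamma)$ is unitarizable for $U(k+r,r)$.
\end{theorem}

\section{Hecke algebra modules}\label{fun}

In this section and the next we allow $q=1$.

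Let $W_d$ be the group of signed permutations of $x_1,\dots,x_d$. Its simple
reflections are the transpositions $s_i=(i,i+1)$, $i<d$, and
$s_d:x_d\mapsto-x_d$. It also acts on variables $X_i$, with
$s_d:X_d\mapsto X_d^{-1}$. For $q<1$, $u>0$, $v\ge0$ the algebra
$\HH_d(q,u,v)$ is generated by Laurent polynomials $f$ in the $X_i$ and by
$T_1,\dots,T_d$. The $T_i$ satisfy the braid relations of $W_d$, and
\begin{gather}
(T_i-q)(T_i+q^{-1})=0\quad(i<d),\qquad (T_d-1)(T_d+uv)=0,\notag\\
T_if-f^{s_i}T_i=(t_i-C_i)(f-f^{s_i}).\label{cross}
\end{gather}
Here $t_i=q$ for $i<d$, $t_d=1$, and
\[
C_i=\frac{q^{-1}X_{i+1}-qX_i}{X_{i+1}-X_i}\quad(i<d),\qquad
C_d=\frac{u-X_d}{1-X_d}\cdot\frac{v+X_d}{1+X_d}.
\]
The graded algebra $\mathbb H_d(c)$ is defined likewise, with polynomials in
the $x_i$, with $T_i^2=t_i=1$, and with
\begin{equation}\label{graded}
C_i=\frac{x_{i+1}-x_i-1}{x_{i+1}-x_i}\quad(i<d),\qquad C_d=\frac{x_d-c}{x_d}.
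\end{equation}
In both cases the operators
\begin{equation}\label{DL}
T_i=t_i+C_i(s_i-1)
\end{equation}
satisfy the relations \cite{Lu}; for $v=0$ this follows by continuity. Since
$C_i\ne0$, the $T_w$, $w\in W_d$, form a basis over the commutative
subalgebra.

The elements $G_d=T_d$, $G_i=T_iG_{i+1}T_i$ commute. By the seminormal form
for generic parameters and specialization, their eigenvalues are among
$q^{2j}$, $-uvq^{2j}$ with $|j|<d$. In the graded case they are $\pm1$. Let
$\sg G_i$ be $1$ on the generalized eigenspaces with positive eigenvalue and
$-1$ on the others, and put $\Gamma=\prod_i\sg G_i$. We call a finite
dimensional module \emph{positive} if it has a Hermitian form for which all
$T_i$ and $X_i$ (or $x_i$) are self-adjoint and
$\langle\Gamma\,\cdot,\cdot\rangle$ is positive definite.

\medskip
Let $V=V_+\oplus V_-$ be the vector representation, $\dim V_+=m$, and let $e$
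be the projection onto $V_+$. We write $e_i$ for $e$ acting in the $i$-th
factor of $V^{\otimes d}$. Fix integers $a\le b$. Let $\chi$ be the
one-dimensional $K$-type $(a^m,b^n)$, and put
\[
\Phi_d(M)=\text{the $\chi$-isotypic part of }M\otimes V^{\otimes d},\qquad
c=\frac{a-b-m+n}2 .
\]
This functor is exact. If $\epsilon_1+\dots+\epsilon_N$ takes a single value
$\deg M$ on $M$, we write $\Phi^{a,b}(M)$ for $\Phi_d(M)$ with
$d=ma+nb-\deg M$. A $K$-type $(\alpha,\beta)$ of $M$ contributes to it if and
only if all $\alpha_i\le a$ and all $\beta_i\le b$. We call such types
\emph{visible}.

Let $\sigma_{M,B}:M\otimes B\to B\otimes M$ be the braiding, defined when one
factor is finite dimensional. It sends a tensor $y\otimes y'$ of weight
vectors to $q^{({\rm wt}\,y,{\rm wt}\,y')}y'\otimes y$ plus terms in which
$y'$ is raised and $y$ is lowered. Put $D_{M,B}=\sigma_{B,M}\sigma_{M,B}$.
Recall that
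\begin{equation}\label{cont}
D_{L(\lambda),V}=q^{2(\lambda_j-j+1)}\quad\text{on}\quad
L(\lambda+\epsilon_j)\subset L(\lambda)\otimes V .
\end{equation}
For $q<1$ put $\HH_d=\HH_d(q,q^{2c},0)$. Let $T_i$, $i<d$, act by
$\sigma_{V,V}$ in the factors $i,i+1$, and let
\[
T_d=e_d,\qquad X_i=q^{N-a-b}D_{M\otimes V^{\otimes(i-1)},V}.
\]
For $q=1$ put $\HH_d=\mathbb H_d(c)$. Let $T_i$, $i<d$, be the flips,
$T_d=2e_d-1$, and $x_i=\Omega+\frac{N-a-b}2$. Here
$\Omega=\sum E_{jl}\otimes E_{lj}$ acts on
$(M\otimes V^{\otimes(i-1)})\otimes V$.

\begin{lemma}\label{act}
These formulas make $\Phi_d(M)$ an $\HH_d$-module, and $\sg G_i=2e_i-1$. The
operators $T_1,\dots,T_d$ generate $\End_{U_q\kk}V^{\otimes d}$.
\end{lemma}

{\bf Proof.} For $q=1$ the action is that of \cite{EFM}; the value of $c$ is
read off from $e_dx_de_d=ce_d$ and $(1-e_d)x_d(1-e_d)=-c(1-e_d)$. The rest is
Schur--Weyl duality.

Let $q<1$. The relations without $T_d$ are standard \cite{OR}. Omitting the
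terms with $E_m,F_m$ from $\sigma$ gives the braiding of $U_q\kk$. Let
$D^\kk$ be the corresponding double braiding. The maps $\sigma_{M,V}$ and
$\sigma_{V,M}$ are block triangular for $V=V_+\oplus V_-$: the first
preserves $V_+$ and the second preserves $V_-$. Therefore
\begin{gather}
eD_{M,V}e=D^\kk e,\qquad (1-e)D_{M,V}^{-1}(1-e)=(D^\kk)^{-1}(1-e),\label{block}\\
\sigma_{B,V}(1\otimes e)\sigma_{V,B}=D^\kk_{V,B}\,(e\otimes1).\notag
\end{gather}
The last equality shows that $G_i=e_iD^\kk$, where $D^\kk$ has positive
eigenvalues and commutes with all $e_j$. Hence $\sg G_i=2e_i-1$. Also
$G_{d-1}$ commutes with $T_d$, which is the braid relation of length four.

Apply (\ref{cont}) to $\mathfrak{gl}_m$ and $\mathfrak{gl}_n$. On
$\chi$-isotypic vectors, $D^\kk$ for the last factor is $q^{2(a-m)}$ on $V_+$
and $q^{2(b-n)}$ on $V_-$. With $u=q^{2c}$, $X=X_d$, $e=e_d$, formula
(\ref{block}) gives
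\begin{equation}\label{corner}
eXe=ue,\qquad (1-e)X^{-1}(1-e)=u(1-e).
\end{equation}
Expanding $eXX^{-1}(1-e)=0$ we get $e(X+X^{-1})(1-e)=0$. Together with
(\ref{corner}) this yields
\begin{equation}\label{bern}
eX-X^{-1}e=u-X^{-1},
\end{equation}
which is (\ref{cross}) for $i=d$, $v=0$. The other relations with $T_d$
involve disjoint factors.

The algebra generated by the $T_i$ contains all $e_i$. So it contains the
blocks of the $T_i$ that interchange adjacent factors $V_+$ and $V_-$. The
last claim now follows from Jimbo's duality \cite{Ji} on
$V_-^{\otimes j}\otimes V_+^{\otimes(d-j)}$; compare \cite{SS}.
\hfill$\square$

\medskip
Two constructions on Hecke algebra modules $Q$ will be needed. For a visible
type put $\hat\alpha=(a-\alpha_m,\dots,a-\alpha_1)$,
$\hat\beta=(b-\beta_n,\dots,b-\beta_1)$ and $j=|\hat\beta|$. Consider the
subspace of $Q$ where $\sg G_i$ is $-1$ for $i\le j$ and $1$ for $i>j$. It is
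stable under $T_i$ for $i\ne j,d$, because $T_i$ commutes with polynomials in
the $G_l$ that are symmetric in $G_i,G_{i+1}$. Let $[Q:\alpha,\beta]$ be the
multiplicity in it of the Specht module $S^{\hat\beta}\otimes S^{\hat\alpha}$.
By Lemma \ref{act} and Schur--Weyl duality,
\begin{equation}\label{mult}
[\Phi^{a,b}(M):\alpha,\beta]=\text{the multiplicity of $(\alpha,\beta)$ in }M .
\end{equation}

Next, let $\Alt_jQ$ be the image of the antisymmetrizer for
$T_1,\dots,T_{j-1}$. It is a module over the generators with indices greater
than $j$, and we take it to be zero for $j>d$. The $N$-th exterior power of
$V$ is $\det$, and the higher ones vanish. Hence
\begin{equation}\label{alt}
\Alt_N\Phi^{a+1,b+1}(M)\simeq\Phi^{a,b}(M),\qquad
\Alt_j\Phi^{a+1,b+1}(M)=0\quad(j>N).
\end{equation}

Let $A_d$ be the algebra of natural endomorphisms of the functor $\Phi_d$.
The algebra $Z$, acting on $M$, maps into the center of $A_d$.

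\begin{proposition}\label{gen}
The homomorphism $\HH_d\otimes Z\to A_d$ is onto.
\end{proposition}
The proof is given in the Appendix.

\begin{lemma}\label{proj}
The functor $\Phi_d$ induces a bijection between the simple Harish-Chandra
modules that it does not annihilate and the simple $A_d$-modules. The algebra
$A_d$ acts faithfully on $\bigoplus_\lambda\Phi_d(L(\lambda))$.
\end{lemma}

{\bf Proof.} Let $P_0=\U\otimes_{U_q\kk}\chi$. Let $M_s^+$ be the generalized
Verma module with highest weight $((a+s)^m,b^n)$, and $M_s^-$ the one with
lowest weight $((-s)^m,0^n)$. By the triangular decomposition, $M_s^-$ is
induced from $U_q\kk$ as a module over the parabolic subalgebra containing
$E_m$. The tensor identity then gives $P_0\simeq M^+_s\otimes M^-_s$ for every
$s$; compare \cite[Ch.~23]{Lu2}. In particular $P_0$ is a Harish-Chandra
module. So $\Phi_d$ is represented by the finitely generated projective
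Harish-Chandra module $P_d=P_0\otimes(V^*)^{\otimes d}$. This gives the first
claim.

The kernels of the maps from $M_s^\pm$ to their finite dimensional quotients
lie in degrees, with respect to $F_m$ and $E_m$, that tend to infinity with
$s$. A fixed vector of $P_0$ has bounded degree in both factors. Hence
homomorphisms to finite dimensional modules separate the vectors of $P_0$, and
so those of $P_d$. Since $A_d\simeq\Phi_d(P_d)$, the second claim follows.
\hfill$\square$

\section{Principal series}\label{ps}

Let $\omega=(\xi,\mu,\nu)$ be a principal parameter. Put $\ell_i=a+b-\mu_i$
and $d_0=\sum_j(a-\xi_j)$. Suppose that all $\ell_i\ge0$ and all $\xi_j\le a$;
otherwise set $\cI(\omega)=0$. Below we give eigenvalues of the $x_i$. For
$q<1$ they are to be read as eigenvalues $q^{2x_i}$ of the $X_i$.

Let $\Delta_i$ be the one-dimensional module over the affine (or graded)
Hecke algebra of $GL_{\ell_i}$ with $T_j=q$ and with weight
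\[
\Big(\frac{\nu_i-\ell_i+1}2,\ \frac{\nu_i-\ell_i+3}2,\ \dots,\
\frac{\nu_i+\ell_i-1}2\Big).
\]
Let $S_\xi$ be the simple module for $GL_{d_0}$ attached to the skew shape
$(a^{m-n})/\xi$, see \cite{Ra}. Its weights correspond to standard tableaux,
the box in row $j$ and column $l$ having the value $l-j+\frac{m-n-a-b}2$. It
is the only simple module with these weights. The last box always has the
value $c$, so setting $T_{d_0}=1$ makes $S_\xi$ an $\HH_{d_0}$-module.

Define $\cI(\omega)=\cI^{a,b}(\omega)$ to be the $\HH_d$-module parabolically
induced from $\Delta_1\otimes\dots\otimes\Delta_n\otimes S_\xi$, where
$d=\sum\ell_i+d_0$. Let $Z$ act on it by the character $q^{2\lambda(\omega)}$,
or by $\lambda(\omega)$ if $q=1$. For fixed $\xi,\mu$ the matrix entries of
$\HH_d\otimes Z$ lie in the ring $\mathcal P=\C[q^{\pm\nu_1},\dots,
q^{\pm\nu_n}]$, or $\mathcal P=\C[\nu]$ if $q=1$. As in \cite{BSV}, we study
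this family by continuation from finite dimensional modules.

\begin{proposition}\label{sub}
1. The action of $\HH_d\otimes Z$ on $\cI(\omega)$ factors through $A_d$.

2. Every simple $A_d$-module is a composition factor of some $\cI(\omega)$.

3. We have $[\Alt_N\cI^{a+1,b+1}(\omega)]=[\cI^{a,b}(\omega)]$, and
$\Alt_j\cI^{a+1,b+1}(\omega)=0$ for $j>N$.

4. If $q=1$, then $[\Phi^{a,b}(I(\omega))]=[\cI^{a,b}(\omega)]$.
\end{proposition}

{\bf Proof.} By the product rule for two rectangular shapes \cite{Ok}, the
type $\chi$ occurs in $L(\lambda')$ if and only if
\begin{equation}\label{sph}
\lambda'_i+\lambda'_{N+1-i}=a+b\ \ (i\le n),\quad
\lambda'_{n+1}=\dots=\lambda'_m=a,\quad\lambda'_{m+1}\le a,
\end{equation}
and then it occurs once. So $\dim\Phi_d(L(\lambda))$ is the number of ways to
reach such a weight from $\lambda$ by adding $d$ boxes one at a time through
dominant weights. Define $\omega_\lambda$ by
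\[
\xi=(\lambda_{n+1},\dots,\lambda_m),\quad\mu_i=\lambda_i+\lambda_{N+1-i},\quad
\nu_i=\lambda_i-\lambda_{N+1-i}+2\rho_i .
\]

Suppose $\Phi_d(L(\lambda))\ne0$. Then $\ell_i\ge0$, $\xi_j\le a$ and
$\lambda_{m+1}\le a$. Add $\ell_1$ boxes to row $1$, then $\ell_2$ boxes to
row $2$, and so on up to row $n$. All the weights met are dominant. From the
last of them, $\tilde\lambda$, the only way to reach (\ref{sph}) is to fill the
middle rows up to $a$. Hence $\Phi_{d_0}(L(\tilde\lambda))$ is the skew shape
module $S_\xi$ \cite{OR}. If $d_0>0$, then $m>n$, so $c\ne0$. Since
$x_{d_0}=c$ on this module, (\ref{corner}) or its classical version forces
$T_{d_0}=1$. By (\ref{cont}) we have found a copy of
$\Delta_1\otimes\dots\otimes S_\xi$ in $\Phi_d(L(\lambda))$. The latter module
is simple by Proposition \ref{gen} and Lemma \ref{proj}. Thus there is a
surjection
\begin{equation}\label{surj}
\cI(\omega_\lambda)\longrightarrow\Phi_d(L(\lambda)).
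\end{equation}

Fix $\xi,\mu$ and take $\lambda_1\gg\dots\gg\lambda_n\gg0$. Then the $\ell_i$
boxes may be distributed arbitrarily between the rows $i$ and $N+1-i$, in any
order. So
\[
\dim\Phi_d(L(\lambda))=\frac{d!\;2^{\ell_1+\dots+\ell_n}}
{\ell_1!\cdots\ell_n!\,d_0!}\dim S_\xi=\dim\cI(\omega_\lambda),
\]
and (\ref{surj}) is an isomorphism. These $\omega_\lambda$ are Zariski dense
in the spectrum of $\mathcal P$. This proves 1. It also proves 3, by
(\ref{alt}) and comparison of traces.

We obtain a homomorphism from $A_d$ to a finite product $\mathcal E$ of matrix
algebras over $\mathcal P$, indexed by the pairs $\xi,\mu$ with the given $d$.
It is injective by (\ref{surj}) and Lemma \ref{proj}. The generators of
$\mathcal P$ are integral over $Z$, so $\mathcal E$ and $A_d$ are finite
$Z$-modules. A simple $A_d$-module is therefore annihilated by a maximal ideal
$\mathfrak m\subset Z$. By the Artin--Rees lemma,
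$A_d\cap\mathfrak m^j\mathcal E\subset\mathfrak mA_d$ for some $j$. So the
module is a subquotient of $\mathcal E/\mathfrak m^j\mathcal E$, which has a
finite filtration by modules $\cI(\omega)$. This proves 2.

Let $q=1$ and use the notation of (\ref{char}). As a
$\mathbb T^r\times K'$-module, $V$ is the sum of $r$ planes and the vector
representation of $K'$. Also $(\C^2)^{\otimes\ell}=\Ind_{S_\ell}^{W_\ell}1$.
Frobenius reciprocity gives an isomorphism of $W_d$-modules
\begin{equation}\label{frob}
\Phi^{a,b}\big(\Ind_{\mathbb T^r\times K'}^K(\mu\otimes R)\big)\simeq
\Ind_{S_{\ell_1}\times\dots\times S_{\ell_r}\times W_{d'}}^{W_d}
\big(1\otimes\Phi^{a,b}(R)\big),
\end{equation}
where $d'=d-\ell_1-\dots-\ell_r$. For $r=n$ it shows that the two modules in 4
have the same dimension. As $L(\lambda)$ is a constituent of
$I(\omega_\lambda)$, they are isomorphic on the dense set above. Their traces
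are polynomial in $\nu$, so 4 follows; compare \cite{Ma}. \hfill$\square$

\medskip
Combining this with Proposition \ref{gen} and Lemma \ref{proj}, we get

\begin{corollary}\label{bij}
Fix a character of $Z$. The functor $\Phi^{a,b}$ gives a bijection from the
simple modules with this character that have a visible type onto the simple
Hecke algebra modules occurring in those $\cI^{a,b}(\omega)$ that have this
character. Every simple module has finite multiplicities. \hfill$\square$
\end{corollary}

\section{Deformation of the parameters}\label{defo}

Let $q<1$. Let $\mathcal X$ be the set of pairs $(\eta,x)$ such that either
$\eta=1$ and $|\im x|<\pi/h$, or $\eta=-1$ and $x\in\mathbb R$. The map
$(\eta,x)\mapsto\eta q^{2x}$ is a bijection of $\mathcal X$ onto $\C^\times$.
We call $\eta$ the \emph{sign}. The group $W_d$ acts on $\mathcal X^d$, with
$s_d$ leaving $\eta_d$ unchanged.

Take a finite set $\Lambda\subset\mathcal X^d$ stable under $W_d$ and complex
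conjugation. Let $\cO$ be the direct sum, over the points of $\Lambda$, of the
rings of holomorphic germs in $x_1,\dots,x_d$. Let $\mathcal K$ be the same
sum of meromorphic germs. Choose a real $c'$ greater than $|x_i|$ for all
coordinates of sign $-1$ of points of $\Lambda$.

Consider the following path of parameters $p$. It starts at $(q,q^{2c},0)$,
runs through $(q,q^{2c},v)$ with $0\le v\le q^{2c'}$, and then through
$(q^t,q^{2tc},q^{2tc'})$ with $1\ge t>0$. We add an end point $p_0$, where
$t=0$. At a point with first coordinate $q^t$, $t>0$, put
$X_i=\eta_iq^{2tx_i}\in\cO$. This turns the $C_i$ into elements
$C_i^p\in\mathcal K$.

For $i<d$ and $y=x_{i+1}-x_i$ we have
\[
C^p_i=\frac{\sinh\frac{th}2(y-1)}{\sinh\frac{th}2y}\ \ \text{if }\eta_i=\eta_{i+1},
\qquad
C^p_i=\frac{\cosh\frac{th}2(y-1)}{\cosh\frac{th}2y}\ \ \text{if }\eta_i\ne\eta_{i+1}.
\]
In the first case $|\im y|<2\pi/h$, so $C_i^p$ is a unit times $(y-1)/y$. In
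the second case $|\im y|<\pi/h$, so $C_i^p$ is a unit.

If $\eta_d=1$, then $X_d\notin(-\infty,0]$, and $C_d^p$ is a unit times
$(x_d-c)/x_d$. If $\eta_d=-1$, then $X_d<-q^{2tc'}\le-v$, and $C_d^p$ is a unit
times $1/x_d$.

Define $C_i^{p_0}$ as the limit for $t\to0$. For $i<d$ it is $(y-1)/y$ if the
signs are equal and $1$ if they differ. For $i=d$ it is $(x_d-c)/x_d$ if
$\eta_d=1$ and $(x_d-c')/x_d$ if $\eta_d=-1$; in the latter case $x_d-c'$ is a
unit. Thus we have proved

\begin{lemma}\label{units}
The ratios $C_i^p/C_i^{p_0}$ are units of $\cO$. Their Taylor coefficients are
continuous on the whole path. \hfill$\square$
\end{lemma}

Define $T_i^p$ by (\ref{DL}), and let $\cA\subset\mathcal K\rtimes W_d$ be
generated by $\cO$ and the $T_i^p$. By the lemma, \emph{$\cA$ depends neither
on $p$ nor on $c'$}. If all signs are $-1$, it does not depend on $c$ either.
The same holds for its parabolic subalgebras. For every $p$ we have
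$\cA=\bigoplus_w\cO T^p_w$, so the braid relations, the quadratic relations
and (\ref{cross}) present $\cA$.

We call finite dimensional $\cA$-modules \emph{local modules}. For $p\ne p_0$
they are the same as finite dimensional $\HH_d(p)$-modules with weights in
$\Lambda$. Indeed, Laurent polynomials in the $X_i$ approximate any element of
$\cO$ to any order, and (\ref{cross}) extends to $\cO$ by continuity. In
particular, every finite dimensional $\HH_d$-module is a local module for a
suitable $\Lambda$.

Likewise, using $p_0$, a local module with all signs $1$ is an
$\mathbb H_d(c)$-module with weights in the strip $|\im x_i|<\pi/h$. A local
module with all signs $-1$ is an $\mathbb H_d(c')$-module with weights in
$(-c',c')^d$. At $p_0$ we define positivity by requiring $T_i,x_i,\eta_i$ to
be self-adjoint.

\begin{proposition}\label{const}
Let $Q$ be a local module. Its positivity, the numbers $[Q:\alpha,\beta]$, and
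the classes of the local modules $\Alt_jQ$ do not depend on $p$.
\end{proposition}

{\bf Proof.} The operators $T_i^p$ on $Q$ are continuous in $p$. The positive
eigenvalues of the $G_i$ stay above $q^{2d}$, so the $\sg G_i$ and $\Gamma$
are continuous too. The numbers $[Q:\alpha,\beta]$ are then given by ranks of
continuous idempotents, and so are constant. The antisymmetrizers are
continuous idempotents commuting with the algebra $\cA$ of the last $d-j$
variables. The images of two nearby ones are isomorphic modules over it.

Define an antilinear anti-involution of $\mathcal K\rtimes W_d$ by
$f^\dagger(x)=\overline{f(\bar x)}$ and $w^\dagger=w^{-1}$. For a root
$w\alpha_i$ put $C^p_{w\alpha_i}=w(C_i^p)$, where $\alpha_i=x_{i+1}-x_i$ for
$i<d$ and $\alpha_d=-x_d$. Let $\delta_p$ be the product of these functions
over the positive roots. Since $\delta_p^{s_i}/\delta_p=(C^p_i)^{s_i}/C^p_i$,
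formula (\ref{DL}) gives
\[
(T_i^p)^\dagger=\delta_p^{-1}T_i^p\,\delta_p .
\]
So the generators at $p$ are self-adjoint for a form
$\langle\cdot,\cdot\rangle$ exactly when every $g\in\cA$ has adjoint
$\delta_pg^\dagger\delta_p^{-1}$.

Suppose $Q$ is positive at $p$ with this form. The element
$\delta_p/\delta_{p'}$ is a self-adjoint unit of $\cO$. Hence
$\langle\cdot,\cdot\rangle_{p'}=\langle\cdot,(\delta_p/\delta_{p'})\cdot\rangle$
is a nondegenerate Hermitian form for which the generators at $p'$ are
self-adjoint. The involution $\Gamma_{p'}$ is self-adjoint as well, being a
real polynomial in the commuting self-adjoint $G_i$. Thus
$\langle\Gamma_{p'}\cdot,\cdot\rangle_{p'}$ is a continuous family of
nondegenerate Hermitian forms. It is positive definite at $p$, and so
everywhere. \hfill$\square$

\medskip
We now look at the end point. Suppose that the points of $\Lambda$ have $d'$
signs $1$ and $d''$ signs $-1$. Let $\varepsilon_\eta\in\cO$ be the idempotent
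of a sequence of signs $\eta$. At $p_0$ the $T_w$ form a group, and
$T_i\varepsilon_\eta=s_i\varepsilon_\eta$ whenever $\eta_i\ne\eta_{i+1}$. So
the $T_w$ permute the $\varepsilon_\eta$ transitively, with stabilizer
$W_{d'}\times W_{d''}$. Hence $\cA$ is a matrix algebra over
\[
\varepsilon_\eta\cA\varepsilon_\eta=
\bigoplus_{w\in W_{d'}\times W_{d''}}\varepsilon_\eta\cO T_w .
\]
A simple reflection of either factor is conjugate to some $s_i$ by a product
of transpositions of opposite signs. The corresponding $T_w\varepsilon_\eta$
is therefore given by (\ref{DL}) and (\ref{graded}) in the variables of that
factor, with $c$ for the first factor and $c'$ for the second.

Consequently $Q\mapsto\varepsilon_\eta Q$ is an equivalence between local
modules and finite dimensional
$\mathbb H_{d'}(c)\otimes\mathbb H_{d''}(c')$-modules with weights in
$\Lambda$. Up to isomorphism it does not depend on $\eta$. For local modules
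$Q'$ of sign $1$ and $Q''$ of sign $-1$, let $Q'*Q''$ be the local module that
corresponds to $Q'\otimes Q''$. The algebras involved do not depend on $c'$ as
subalgebras of $\mathcal K\rtimes W_d$, so neither does $Q'*Q''$.

Normalize a principal parameter $\omega$ so that for each $i$ either
$|\im\nu_i|<2\pi/h$ or $\im\nu_i=2\pi/h$. Suppose there are $r$ indices of the
second kind. Deleting them gives a parameter $\omega'$ for $U(m-r,n-r)$. The
deleted pairs form a parameter $\omega''$ for $U_q\mathfrak u_{r,r}$, and
$\cI(\omega'')$ is a local module of sign $-1$.

\begin{proposition}\label{prod}
1. The operation $*$ is exact. It sends distinct pairs of simple modules to
distinct simple modules.

2. For nonzero $Q',Q''$, the module $Q'*Q''$ is positive if and only if both
$Q'$ and $Q''$ are.

3. At $p_0$ we have $Q'*Q''=\Ind_{W_{d'}\times W_{d''}}^{W_d}(Q'\otimes Q'')$
as $W_d$-modules.

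4. $\Alt_N(Q'*Q'')\simeq\bigoplus_j\Alt_{N-j}Q'*\Alt_jQ''$.

5. $\cI(\omega)\simeq\cI(\omega')*\cI(\omega'')$, where $\cI(\omega')$ is
taken for $q=1$.
\end{proposition}

{\bf Proof.} Statements 1 and 3 follow from the equivalence. By Proposition
\ref{const} we may check 2 and 4 at $p_0$. There the spaces
$\varepsilon_\eta Q$ are orthogonal, and the $T_w$ permute them isometrically.
The element $\Gamma$ is $-1\in W_d$, and it restricts to
$\Gamma'\otimes\Gamma''$. If $Q',Q''$ are positive, the product form extends to
$Q'*Q''$ and makes it positive. Conversely, if $Q'*Q''$ is positive, restrict
$\langle\Gamma''\cdot,\cdot\rangle$ to a copy of $Q'$ in $Q'\otimes Q''$, and
argue likewise for $Q''$. This proves 2.

For 4, group the sequences $\eta$ by the number $j$ of signs $-1$ among the
first $N$. The group $S_N$ permutes these beginnings transitively, with
stabilizer $S_{N-j}\times S_j$. So its sign component is the product of the
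sign components for the two factors.

For 5, note that $\Delta_i$ and $S_\xi$ are the same local modules at all $p$.
Indeed, the conditions $T_j=t_j$ say that $C_j(s_j-1)$ acts by zero, and
$S_\xi$ is determined by its simplicity for $GL_{d_0}$ and its weights.
Induction is the tensor product with $\cA$ over a parabolic subalgebra, so it
does not depend on $p$. Now take $p=p_0$, and let $\eta$ be the sequence of
signs of the inducing module. Then $\varepsilon_\eta\cI(\omega)$ is induced to
$\varepsilon_\eta\cA\varepsilon_\eta$ from the same module, so it equals
$\cI(\omega')\otimes\cI(\omega'')$. \hfill$\square$

\section{Auxiliary statements on $U(k+r,r)$}\label{small}

In this section all parameters $\gamma$ are $k$-small, and $\|\cdot\|$ is the
Euclidean norm. The vectors of $I_k(\gamma)$ fixed by $U(k+r)$ form the
$U(r)$-module
\begin{equation}\label{fixed}
I_k(\gamma)^{U(k+r)}=\Ind_{\mathbb T^r}^{U(r)}\mu .
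\end{equation}
It contains the type with extreme weight $\mu$ once, and all its other types
have longer highest weights. So the characters of the modules (\ref{fixed})
are linearly independent for $\mu$ in different $S_r$-orbits.

\begin{lemma}\label{lang}
The module $I_k(\gamma)$ has a unique simple quotient $J_k(\gamma)$, and these
quotients are pairwise non-isomorphic. All other composition factors of
$I_k(\gamma)$ have the form $J_k(\gamma')$ with $\gamma'\sim\gamma$ and
$\|\mu'\|>\|\mu\|$. The module $J_k(\gamma)$ contains the type that is trivial
on $U(k+r)$ and has extreme weight $\mu$ on $U(r)$.
\end{lemma}

{\bf Proof.} First let $\nu=0$. The stabilizer of $\mu$ in the restricted Weyl
group is generated by the sign changes and by the transpositions $(i,j)$ with
$\mu_i=\mu_j$. The corresponding rank one principal series are irreducible.
For $GL_2(\C)$ this always holds. For $U(k+1,1)$, with trivial type of $U(k)$,
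reducibility at $\nu=0$ requires $|\mu_i|\in k+1+2\Z_{\ge0}$ \cite{Kr}. So the
$R$-group is trivial, and $I_k(\gamma)$ is irreducible \cite[Ch.~XIV]{Kn}.
Applying this to the indices with $\nu_i=0$, we see that every $I_k(\gamma)$
is a standard module of the Langlands classification. Different $\gamma$ give
inequivalent Langlands data.

Any composition factor is a quotient of a module induced, with weakly dominant
exponent, from characters of $(\C^\times)^{r-s}$ and a discrete series of
$U(k+s,s)$. The infinitesimal character of this discrete series consists of
$k+2s$ distinct numbers in $\frac{k-1}2+\Z$ of absolute value less than
$\frac{k+1}2$. There are only $k$ such numbers. Hence $s=0$, the
representation of $U(k)$ is trivial, and the factor is $J_k(\gamma')$ with
$\gamma'\sim\gamma$.

For factors other than the Langlands quotient, $\|\nu'\|<\|\nu\|$
\cite[IV.4.13]{BW}. Since $\|\mu\|^2+\|\nu\|^2$ is constant on the class of
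$\gamma$, we get $\|\mu'\|>\|\mu\|$. The last claim follows from
(\ref{fixed}). \hfill$\square$

\medskip
Inverting a unitriangular matrix gives (\ref{kappa}), so far with coefficients
that may depend on $k$.

\begin{lemma}\label{sign}
The module $J_k(\gamma)$ has a nondegenerate invariant Hermitian form. If this
form is definite on the vectors fixed by $U(k+r)$, then it is definite.
\end{lemma}

{\bf Proof.} The \emph{signature} of a form is the pair of $K$-characters of
its positive and negative parts. Let $\mathcal C$ be the $\Z$-span of
$\ch I_k(\gamma)$ over all $k$-small $\gamma$. By (\ref{kappa}) it contains all
$\ch J_k(\gamma)$. We claim that both parts of the signature of $J_k(\gamma)$
lie in $\mathcal C$. We use Vogan's method \cite[\S3]{Vo} and descending
induction on the bounded integer $\|\mu\|^2$.

The parameters $(\mu,t\nu)$, $0\le t\le1$, are $k$-small. The element $-1$ of
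the restricted Weyl group fixes $\mu$. So the intertwining operators give an
analytic family of invariant Hermitian forms on the modules $I_k(\mu,t\nu)$.
The form is definite at $t=0$ and degenerate for finitely many $t$. At each
$t$ the layers of the Jantzen filtration carry nondegenerate invariant forms,
and the top layer is the Langlands quotient. The signature just to the right
of $t$ is the sum of the signatures of the layers. Just to the left it is the
same sum with the odd layers reversed.

Thus the signature of $J_k(\gamma)$ differs from $(\ch I_k(\gamma),0)$ by an
integral combination of signatures of lower layers, possibly reversed. The
signature of such a layer is a sum of signatures of simple factors and of
pairs $(\ch J,\ch J)$ for simple factors $J$. By Lemma \ref{lang} these factors
are $J_k(\gamma')$ with $\gamma'$ $k$-small and $\|\mu'\|>\|\mu\|$. This proves
the claim.

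By (\ref{fixed}), an element of $\mathcal C$ that contains no type trivial on
$U(k+r)$ is zero. Apply this to the part of the signature that vanishes on the
fixed vectors. \hfill$\square$

\section{Classification of simple modules}\label{cls}

Write $\Phi^a=\Phi^{a,a}$. Its parameter $c=(n-m)/2$ is the same for
$U_q\mathfrak u_{m,n}$ and for $U(m-r,n-r)$. For $\gamma\in\mathcal S_r$ put
\[
\cI_a(\gamma)=\cI^{a,a}(\omega''),\qquad\omega''=(\mu,\ \nu+2\pi i/h).
\]
This is a local module of sign $-1$, and its definition does not involve $k$.

Let $\gamma$ be $k$-small, and let $a>0$ satisfy $2a>\mu_i'$ for all
$\gamma'\sim\gamma$ and all $i$. For $U(k+r,r)$ we use the functor
$\Phi^{0,2a}$. It takes values in $\mathbb H_{d''}(-c')$-modules, where
\[
c'=a+k/2 .
\]
Replacing $T_{d''}$ by $-T_{d''}$ turns them into
$\mathbb H_{d''}(c')$-modules. This preserves positivity, as it multiplies
$\Gamma$ by $\pm1$.

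The module $\cI^{0,2a}(0,\mu,\nu)$ has $d_0=0$ and $\ell_i=2a-\mu_i$. The
coordinates of its weights have absolute value at most
\[
\max_i\frac{\nu_i+2a-\mu_i-1}2<c' ;
\]
here we use exactly the condition of $k$-smallness. So it is a local module of
sign $-1$. It is induced from the same $\Delta_i$ as $\cI_a(\gamma)$, and
therefore equals $\cI_a(\gamma)$. Put
\[
\cJ_a(\gamma)=\Phi^{0,2a}(J_k(\gamma)),
\]
regarded as a local module of sign $-1$.

\begin{lemma}\label{stable}
The modules $\cJ_a(\gamma')$, $\gamma'\sim\gamma$, are simple and pairwise
non-isomorphic. They and the numbers $\kappa$ do not depend on $k$. Moreover,
\[
\Alt_{2r}\cJ_{a+1}(\gamma)\simeq\cJ_a(\gamma),\qquad
\Alt_j\cJ_{a+1}(\gamma)=0\quad(j>2r).
\]
\end{lemma}

{\bf Proof.} By Lemma \ref{lang} each $J_k(\gamma')$ has a visible type. So
Corollary \ref{bij} gives the first claim. By Proposition \ref{sub}.4, the
multiplicity of $\cJ_a(\gamma')$ in $\cI_a(\gamma)$ is that of $J_k(\gamma')$
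in $I_k(\gamma)$. Hence $\cJ_a(\gamma)$ is the only factor of $\cI_a(\gamma)$
that occurs in no $\cI_a(\gamma')$ with $\gamma'\sim\gamma$ and
$\|\mu'\|>\|\mu\|$. This description is free of $k$. The multiplicities, and
so the $\kappa$, are then free of $k$ too.

Finally, $[\cJ_a(\gamma)]=\sum\kappa(\gamma,\gamma')[\cI_a(\gamma')]$, and the
same holds for $a+1$. It remains to apply Proposition \ref{sub}.3 for
$U_q\mathfrak u_{r,r}$. \hfill$\square$

\medskip
{\bf Proof of Theorem \ref{T1}.} Fix a central character $\zeta$. Let
$\Pi_\zeta$ be the finite set of pairs $(R,\gamma)$ to which the theorem
assigns this character. There are finitely many normalized parameters $\omega$
with $q^{2\lambda(\omega)}=\zeta$. The negative entries of $\zeta$ come exactly
from $\omega''$, and the other entries determine $\lambda(\omega')$. Take $a$
so large that all these $\cI^{a,a}(\omega)$ are nonzero, and that for all
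$(R,\gamma)\in\Pi_\zeta$ we have $\Phi^a(R)\ne0$ and Lemma \ref{stable}
applies.

By Corollary \ref{bij} for $q=1$, the composition factors of the modules
$\cI(\omega')$ are exactly the $\Phi^a(R)$. The class of a classical principal
series is unchanged by permuting the pairs $(\mu_i,\nu_i)$ and by changing the
signs of the $\nu_i$. So by Proposition \ref{sub}.4 and Lemma \ref{lang}, the
composition factors of the $\cI(\omega'')$ are exactly the $\cJ_a(\gamma)$. By
Proposition \ref{prod}, the composition factors of the $\cI(\omega)$ are
therefore the modules $\Phi^a(R)*\cJ_a(\gamma)$ with $(R,\gamma)\in\Pi_\zeta$,
and these are distinct.

Now apply Corollary \ref{bij} for $q<1$. There is a unique simple module
$\cL(R,\gamma)$ with central character $\zeta$ such that
\begin{equation}\label{main}
\Phi^a(\cL(R,\gamma))\simeq\Phi^a(R)*\cJ_a(\gamma).
\end{equation}
Each simple module with central character $\zeta$ and a visible type is
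obtained exactly once.

The module $\cL(R,\gamma)$ does not depend on the large integer $a$. Indeed,
apply $\Alt_N$ to (\ref{main}) for $a+1$. In Proposition \ref{prod}.4, the
terms with $j<2r$ vanish by (\ref{alt}) for $U(m-r,n-r)$, and those with
$j>2r$ vanish by Lemma \ref{stable}. The term $j=2r$ gives (\ref{main}) for
$a$. Every type is visible for large $a$, so we have a bijection.

By (\ref{mult}) and Proposition \ref{const}, the multiplicities of visible
types can be computed from the $W_d$-module (\ref{main}) at $p_0$. There
$\cI_a(\gamma')$ is induced from the trivial representation of
$\prod_iS_{2a-\mu_i'}$. By Proposition \ref{prod}.3 and (\ref{frob}), the class
of (\ref{main}) as a $W_d$-module is
\[
\sum_{\gamma'}\kappa(\gamma,\gamma')\,
\big[\Phi^a\big(\Ind_{\mathbb T^r\times K'}^K(\mu'\otimes R)\big)\big].
\]
Now (\ref{mult}) for $q=1$ gives (\ref{char}) on visible types. Letting
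$a\to\infty$ completes the proof. \hfill$\square$

\section{Unitarizable modules}\label{unit}

Let $M^h$ be the $K$-finite Hermitian dual of a simple module $M$, quantum or
classical. The power sums in $Z$ are self-adjoint, because they act by real
scalars on the modules $L(\lambda)$, which have nondegenerate invariant forms.
So the central character of $M^h$ is the complex conjugate of that of $M$. In
particular, a unitarizable module has a self-conjugate central character.

\begin{proposition}\label{test}
Let $M$ be a simple quantum or classical module with self-conjugate central
character, and let $\Phi^{a,b}(M)\ne0$. Then $\Phi^{a,b}(M)$ is positive if and
only if $M$ has an invariant Hermitian form which is positive definite on all
visible isotypic components.
\end{proposition}

{\bf Proof.} The module $V$ has an invariant form which is positive on $V_+$
and negative on $V_-$. Together with the pairing of $M$ and $M^h$, it gives a
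nondegenerate pairing of $\Phi_d(M)$ and $\Phi_d(M^h)$. The involution
$*\otimes*$ flips the universal $R$-matrix, so $\sigma_{M,B}$ is adjoint to
$\sigma_{B,M^h}$. Hence each generator of $\HH_d$ is adjoint to itself. For
$q=1$ this is clear from the formulas.

An invariant form on $M$ thus gives a form on $\Phi_d(M)$ with self-adjoint
generators. By Lemma \ref{act}, $\Gamma=(2e-1)^{\otimes d}$, so twisting by
$\Gamma$ makes the form on $V^{\otimes d}$ positive definite. Therefore
$\langle\Gamma\cdot,\cdot\rangle$ is positive definite exactly when the form on
$M$ is positive definite on the visible components.

It remains to see that a form making $\Phi_d(M)$ positive arises in this way.
Such a form gives $\Phi_d(M)\simeq\Phi_d(M^h)$. Then $M\simeq M^h$ by Corollary
\ref{bij}, so $M$ has a nondegenerate invariant Hermitian form. The form it
induces on the simple module $\Phi_d(M)$ is a real multiple of the given one.
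\hfill$\square$

\medskip
{\bf Proof of Theorem \ref{T2}.} The central character of
$\cL=\cL(R,\gamma)$ is self-conjugate if and only if the infinitesimal
character of $R$ is. So we may assume that both are. An invariant form on a
simple module is unique up to a scalar, and the sets of visible types increase
with $a$ and exhaust all types. By Proposition \ref{test}, $\cL$ is
unitarizable if and only if $\Phi^a(\cL)$ is positive for all large $a$. The
same holds for $R$.

By (\ref{main}) and Propositions \ref{const} and \ref{prod}.2, $\Phi^a(\cL)$ is
positive if and only if both $\Phi^a(R)$ and $\Phi^{0,2a}(J_k(\gamma))$ are. If
$J_k(\gamma)$ is unitarizable, the last module is positive. Conversely, suppose
it is positive for all large $a$. Each type trivial on $U(k+r)$ is visible to
$\Phi^{0,2a}$ for large $a$. So the form of $J_k(\gamma)$ is definite on the
$U(k+r)$-fixed vectors, and $J_k(\gamma)$ is unitarizable by Lemma \ref{sign}.
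\hfill$\square$

\begin{corollary}
Unitarizability of the classical module $J_k(\gamma)$ is the same for all $k$
for which $\gamma$ is $k$-small. \hfill$\square$
\end{corollary}

Call $\gamma$ \emph{unitary} if these modules are unitarizable. The simple
unitarizable quantum modules fall into the following series.

\medskip
{\it The classical series:} $r=0$. These modules correspond to the irreducible
unitary representations of $U(m,n)$ with $|\im\lambda_j|<\pi/h$, and have the
same $K$-types.

{\it The strange series of rank $r$,} $1\le r\le n$. These are the modules
$\cL(R,\gamma)$ with $R$ unitarizable and $\gamma\in\mathcal S_r$ unitary. The
strange series of \cite{GIK} has $r=1$. That of \cite{B} has $r=n$, since all
entries of its central character are negative.

\medskip
For $r\le2$ the unitary parameters can be listed directly. For the groups
$SU(N,2)$ compare \cite{KS2}.

\begin{proposition}\label{two}
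Every $\gamma\in\mathcal S_1$ is unitary. For $\gamma\in\mathcal S_2$ put
\[
\nu_\pm=\frac{\nu_1\pm\nu_2}2,\qquad
\Theta=\frac{|\mu_1-\mu_2|}2+\{1,2,3,\dots\}.
\]
Then $\gamma$ is unitary if and only if $\nu_-\in\Theta$ or the open interval
$(\nu_-,\nu_+)$ does not meet $\Theta$.
\end{proposition}

{\bf Proof.} By Lemma \ref{sign} it suffices to examine the long intertwining
operator on the space (\ref{fixed}). For $r=1$ this space is a line.

For $r=2$ it contains each spin $j\in|\mu_1-\mu_2|/2+\Z_{\ge0}$ once. The
operator is a product of four rank one operators \cite[Ch.~VII]{Kn}. Two of
them belong to $U(k+1,1)$. They meet only one type of its maximal compact
subgroup, and this type is one-dimensional, so they act by scalars. The other
two belong to $SL_2(\C)$, with parameters $\nu_1\mp\nu_2$. Normalize the
product to be $1$ on the lowest spin. By the standard formula for $SL_2(\C)$,
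its value on spin $j$ is
\[
\prod_{l\in\Theta,\ l\le j}\frac{(l-\nu_-)(l-\nu_+)}{(l+\nu_-)(l+\nu_+)} ;
\]
there are no extra signs, since the form is definite at $\nu=0$. The negative
factors are those with $\nu_-<l<\nu_+$. So all the values are nonnegative
exactly when there is no such factor, or when the first one is preceded by a
zero factor $l=\nu_-$. \hfill$\square$

\medskip
The unitary duals of $U(m,1)$ and $U(m,2)$ are known \cite{Kr,KS,WZ}. So
Theorem \ref{T2} and Proposition \ref{two} give an explicit list for $n\le2$.
For the case singled out in \cite{Va} it reads as follows.

\begin{corollary}
The simple unitarizable Harish-Chandra modules over $U_q\mathfrak u_{2,2}$ are
parametrized, without repetitions, by

1. the unitarizable $R\in\mathcal R_{2,2}$;

2. the triples $(R,\mu,\nu)$ with $R\in\mathcal R_{1,1}$ unitarizable,
$\mu\in\Z$ and $\nu\ge0$;

3. the $\gamma\in\mathcal S_2$ that satisfy the condition of Proposition
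\ref{two}. \hfill$\square$
\end{corollary}

\section{Appendix}

Here we prove Proposition \ref{gen}. Let $A'_d\subset A_d$ be the image of
$\HH_d\otimes Z$.

Let $q=1$. Filter $A_d\simeq\Phi_d(P_d)$ by the degree in the enveloping
algebra. The graded algebra is $(S\mathfrak p\otimes\End V^{\otimes d})^K$,
where $\mathfrak p$ is the space of block off-diagonal matrices $y$. By the
first fundamental theorem of invariant theory, it is generated by the
permutations, the $e_i$, the matrix $y$ acting in one factor, and the traces of
powers of $y$. These are symbols of elements of $\C W_d$, of the $x_i$, and of
the Gelfand invariants. Hence $A'_d=A_d$.

Now let $q<1$. We use partial traces, as in the construction of Markov traces
of type $B$ \cite{La}. Fix nonzero $\U$-morphisms $\iota:\C\to V^*\otimes V$
and $\epsilon:V^*\otimes V\to\C$. Since
$\Phi_{d+1}(M\otimes V^*)=\Phi_d(M\otimes V^*\otimes V)$, we can define
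$\tr:A_{d+1}\to A_d$ by
\[
(\tr\phi)_M=\Phi_d(1\otimes\epsilon)\circ\phi_{M\otimes V^*}\circ
\Phi_d(1\otimes\iota).
\]
Map $A_d$ to $A_{d+1}$ by evaluating on $M\otimes V$. By naturality, $\tr$ is a
map of $A_d$-bimodules. Here $\HH_d$ goes to the subalgebra of $\HH_{d+1}$
generated by the elements with indices at least $2$. It suffices to prove the
two lemmas below.

\begin{lemma}
$A_d=\sum_{l\ge0}\tr^l(\HH_{d+l})$.
\end{lemma}

{\bf Proof.} Let $P=P_d$, and let $\theta\in\Phi_d(P)$ be the universal vector,
so that $\phi\mapsto\phi\theta$ identifies $A_d$ with $\Phi_d(P)$. The
components of $\theta$ span a $U_q\kk$-module $P^0$ which generates $P$. For a
finite dimensional $U_q\kk$-module $Y$, the $\chi$-isotypic vectors of
$P^0\otimes Y$ are the $(1\otimes f)\theta$ with
$f\in\Hom_{U_q\kk}(V^{\otimes d},Y)$.

Put $B=V^{\otimes l}$. The iterated trace uses the nested maps
$\iota_l:\C\to B^*\otimes B$ and $\epsilon_l:B^*\otimes B\to\C$. Consider the
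morphism
\[
\pi_l=(1\otimes\epsilon_l)D_{P\otimes B^*,B}:\ P\otimes B^*\otimes B\to P .
\]
For any $M$ we have
\begin{equation}\label{DD}
D_{M\otimes B^*,B}=(1\otimes\sigma_{B,B^*})(D_{M,B}\otimes1)
(1\otimes\sigma_{B^*,B}).
\end{equation}
So $\pi_l(P^0\otimes B^*\otimes B)=\U_BP^0$, where $\U_B\subset\U$ is the span
of the matrix entries of $D_{\cdot,B}\in\U\otimes\End B$.

The sum of the $\U_B$ over all finite dimensional $B$ is the locally finite
part of $\U$ under the adjoint action. Its product with the Cartan subalgebra
is all of $\U$ (see \cite[7.1]{Jo}, \cite{BS}). Every simple $B$ is a summand
of some $V^{\otimes l}$ twisted by a power of $\det$, and the twist multiplies
$\U_B$ by a Cartan element. Hence
\[
P=\sum_l\pi_l(P^0\otimes B^*\otimes B).
\]
By complete reducibility over $U_q\kk$, the space $\Phi_d(P)$ is spanned by the
vectors $(\pi_l\otimes1)(1\otimes f)\theta$, where
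$f:V^{\otimes d}\to B^*\otimes B\otimes V^{\otimes d}$ is a $U_q\kk$-morphism.
By duality $f=(1\otimes\psi)(\iota_l\otimes1)$ with
$\psi\in\End_{U_q\kk}V^{\otimes(l+d)}$. The vector then equals
$\tr^l(D_{\cdot,B}\,\psi)\theta$. Finally, $\psi$ comes from $\HH_{d+l}$ by
Lemma \ref{act}, and $D_{\cdot,B}$ is a scalar multiple of a word in $X_1$ and
$T_1^{\pm1},\dots,T_{l-1}^{\pm1}$. \hfill$\square$

\begin{lemma}
$\tr(A'_{d+1})\subset A'_d$.
\end{lemma}

{\bf Proof.} The power sums $z_j=\sum_i\zeta_i^j$, $j\in\Z$, generate $Z$. By
(\ref{cont}),
\begin{equation}\label{pow}
z_j|_{M\otimes V}=z_j|_M\otimes1+(q^{2j}-1)\,(q^{N-1}D_{M,V})^j
\end{equation}
for finite dimensional $M$. This is an identity in $\U\otimes\End V$, so it
holds for all $M$. It shows that $Z$, acting on $M\otimes V^{\otimes d}$, lies
in $A'_d$. It also shows that $A'_{d+1}=\HH_{d+1}\cdot Z|_{M\otimes V}$. By the
bimodule property it suffices to prove $\tr\HH_{d+1}\subset A'_d$.

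The trace $\tr X_1^j$ is the action on $M$ of an element of $\U$. It commutes
with $\U$ on every module, so it is central. Since
$q^{\epsilon_1+\dots+\epsilon_N}$ acts on $\Phi_d$ by a scalar, $\tr X_1^j$
lies in the image of $Z$.

\medskip
{\bf Case 1.} $d=0$. The algebra $\HH_1$ is spanned by the $X^j$ and $X^je$. By
(\ref{pow}), $X$ is a multiple of $z_1|_{M\otimes V}-z_1|_M$. The first term
comes from the center of $A_0$, and the second is central in $A_1$. Hence
$\tr(X\phi)=\tr(\phi X)$ for all $\phi\in A_1$. By (\ref{bern}),
\[
\tr(X^{j+1}e)=\tr(X^jeX)=\tr(X^{j-1}e)+\tr(uX^j-X^{j-1}).
\]
So it remains to treat $\tr e$ and $\tr(Xe)$. The first is a scalar. For the
second use (\ref{DD}) with $B=V$. The vector
$\sigma_{V^*,V}(1\otimes e)\iota(1)$ lies in $V_+\otimes V_+^*$, and the
pairing $\epsilon\sigma_{V,V^*}$ vanishes on $V_-\otimes V_+^*$. So only the
block $eD_{M,V}e=D^\kk e$ contributes. It is a scalar on $\chi\otimes V_+$, and
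so $\tr(Xe)$ is a scalar.

\medskip
{\bf Case 2.} $d>0$. There are three double cosets of $W_d$ in $W_{d+1}$. Their
shortest elements are $1$, $s_1$ and $w_1=s_1\cdots s_{d+1}\cdots s_1$, and the
last coset equals $W_dw_1$. By (\ref{cross}), $X_1^jT_1-T_1X_2^j$ is a Laurent
polynomial. Hence all $fT_w$ with $w$ in the first two cosets lie in
\[
\mathcal N=\sum_j\HH_dX_1^j+\HH_dT_1\HH_d .
\]
The trace $\tr T_1$ is an endomorphism of the simple module $V$, so it is a
scalar. Thus $\tr\mathcal N\subset A'_d$.

Put $\tau=T_d\cdots T_1=\sigma_{V,V^{\otimes d}}$. By (\ref{cross}) and the
quadratic relations, $\tau^{-1}X_{d+1}^jT_{d+1}\tau$ equals $X_1^jT_{w_1}$ plus
terms $fT_w$ with $w$ shorter than $w_1$. Those terms lie in $\mathcal N$.
Therefore
\[
\HH_{d+1}=\mathcal N+\sum_j\HH_d\;\tau^{-1}X_{d+1}^jT_{d+1}\tau .
\]
In the trace, $X_{d+1}^jT_{d+1}$ is the element $X^je\in A_1$ evaluated on
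$M\otimes V^*\otimes V^{\otimes d}$. By naturality it is conjugate, by
$\sigma_{V^*,V^{\otimes d}}$, to the same element evaluated on
$M\otimes V^{\otimes d}\otimes V^*$. The product of this braiding and $\tau$ is
$\sigma_{V^*\otimes V,V^{\otimes d}}$, through which $\iota$ and $\epsilon$
slide. Hence
\[
\tr\big(\tau^{-1}X_{d+1}^jT_{d+1}\tau\big)_M=\tr(X^je)_{M\otimes V^{\otimes d}} .
\]
By Case 1 this is an element of $Z$ acting on $M\otimes V^{\otimes d}$. So it
lies in $A'_d$. \hfill$\square$

\end{document}
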